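\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\G}{\mathcal G}
\newcommand{\Po}{\mathcal P}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Fluctuations of the winding number of $N$ non-crossing directed
polymers in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study $N$ non-crossing directed polymers on a cylinder with white-noise
disorder. At any finite length, the gaps in the spectrum of the transfer
operator that counts windings are shown to have independent, exponentially
distributed areas. These areas determine all the thermal cumulants of the
winding number. For every $N$ and every strength of disorder, we deduce a
central limit theorem for the thermal-averaged winding number, with an
explicit variance, and the covariances of all the free energies. The proofs
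do not use replicas.
\end{abstract}

\section*{Introduction}

The number of turns $W$ that a directed polymer makes around a disordered
cylinder has thermal fluctuations and sample-to-sample fluctuations. The
former are fixed on average by the statistical tilt symmetry~\cite{SVBO}. The
latter are not. Brunet~\cite{Brunet} computed the variance of the thermal
average $\overline W$ for one infinitely long polymer by the replica Bethe
Ansatz, building on the free energy found in~\cite{BD}.

For one polymer, Gu and Komorowski have since proved a central limit
theorem~\cite{GK1} and written its variance as an average over three Brownian
bridges~\cite{GK2}. Corwin, Gu and Sorensen~\cite{CGS} found the joint Gaussian
limit of the free energies at different tilts. Arrays of flux lines, however,
contain many polymers that do not cross. Their free energy was studied with
replicas at finite density in~\cite{Kardar,EK}. On a finite cylinder, De Luca
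and Le Doussal~\cite{DLD} recently obtained the variance of the free energy of
two lines from a nested Bethe Ansatz. They do not treat the winding number,
and they note that a derivation without replicas is lacking.

This paper contains two results. The first holds at every finite length: it
gives the law of the spectrum of the transfer operator in terms of independent
exponential variables. The second extends Brunet's formula, with a proof, to
any number of lines.

We borrow from the theory of periodic integrable systems. Gap integrals as
action variables go back to~\cite{FM}, and the spectral curve of the heat
operator to~\cite{Krichever}. Gibbs measures were written in action-angle
variables in~\cite{MV}. For dimers, Kenyon and Okounkov~\cite{KO} showed that
the areas used below are coordinates on spectral curves, and Goncharov and
Kenyon~\cite{GoK} gave the Poisson structure. What is added here is the law of
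the areas in a random medium, and its consequences.

Section~1 sets up the spectral problem, Section~2 states the results, and
Section~3 derives them. Three appendixes supply the technical steps.

\section{Definitions, notations and spectrum of the transfer operator}

The cylinder has circumference $1$ and carries a Gaussian white noise $\eta$ of
variance $\gamma>0$. Brackets denote disorder averages, a bar denotes thermal
averages, and $\|X\|=\langle|X|^2\rangle^{1/2}$. On the unrolled cylinder, let
$Z(x,x')$ be the value at time $t$ of the It\^o solution of
$\partial_sZ=\frac12\partial_x^2Z+\eta Z$ started from $\delta(x-x')$. For
$z=a+ib$, the transfer operator has the kernel
\begin{equation}
\G_z(x,x')=\sum_{W\in\mathbb Z}e^{zW}Z(x+W,x'),\qquad 0\le x,x'<1 .
\end{equation}
Let $\mu_1(z),\mu_2(z),\dots$ be its eigenvalues, by decreasing modulus.

For $N$ non-crossing lines, $W$ is the total signed number of crossings of
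$x=0$. Each crossing permutes the lines cyclically. By the Karlin--McGregor
formula~\cite{KM}, their partition function with weight $e^{zW}$ is therefore
$\det\G_{z+i\pi(N-1)}(x_p,x'_q)$. The leading eigenvalue of this $N$-line
kernel is $e^{\Lambda_N(z)}$, where
\begin{equation}
\Lambda_n(z)=\log\,[\mu_1\cdots\mu_n]\big(z+i\pi(n-1)\big),\qquad\Lambda_0=0.
\end{equation}
If the medium is repeated with period $t$ along the cylinder, the derivatives
of $\Lambda_N$ at $0$ are the thermal cumulants of $W$ per period. For lines of
length $t$ that have free ends, or that close up on the torus, one has in
every sample
\begin{equation}
\big|\overline W-\Lambda_N'(0)\big|\le2N. \label{ends}
\end{equation}

Appendix~A proves (\ref{ends}) and the following facts. The function
$\Lambda_n$ is real on the real axis, analytic for $|b|<\pi$, and continuous
for $|b|\le\pi$. Set
\begin{equation}
\begin{aligned}
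h_n(a)&=\frac1\pi\Im\Lambda_n(a+i\pi),\\
g_n(a)&=2\Re\Lambda_n(a+i\pi)-\Lambda_{n-1}(a)-\Lambda_{n+1}(a).
\end{aligned}\label{hg}
\end{equation}
Thus $g_n(a)=\log|\mu_n/\mu_{n+1}|(a+i\pi n)\ge0$ is the $n$-th spectral gap.
The function $h_n$ is non-decreasing and takes all real values, and $g_n$
vanishes unless $h_n$ is an integer. In the strip $0<b<\pi$, $\Im\Lambda_n$ is
the Poisson integral of its boundary values, so that
\begin{equation}
\Lambda_n'(z)=\int\frac{h_n(a')\,da'}{4\cosh^2\frac{z-a'}2}. \label{poisson}
\end{equation}
The \emph{areas} of the gaps are
\begin{equation}
A_{n,m}=\int_{\{a\,:\,h_n(a)=m\}}g_n(a)\,da,\qquad n\ge1,\quad m\in\mathbb Z.
\label{areas}
\end{equation}

We use the tilt symmetry in the following form. Let
$\tilde\eta(x,s)=\eta(x+s/t,s)$. Adding one turn to every path gives
\[
\G_{z+1/t}(x,x';\eta)=e^{z+1/(2t)-(x-x')/t}\,\G_z(x,x';\tilde\eta).
\]
Hence $\Lambda_n(z)-ntz^2/2$ and
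\begin{equation}
u_n(a)=h_n(a)-nta
\end{equation}
are stationary under $a\to a+1/t$. The $x$-independent modes of the noise only
multiply $\G_z$ by $e^{\eta_0-\gamma t/2}$, where $\eta_0=\int_0^t\!\int_0^1\eta$.
The other Fourier modes are permuted by $\eta\to\tilde\eta$ along infinite
orbits, so this map is ergodic on them.

\section{Winding number of $N$ directed polymers}

\paragraph{First result.}
\emph{For all $t>0$ and $\gamma>0$, the areas $A_{n,m}$ are independent, and}
\begin{equation}
\operatorname{Prob}(A_{n,m}>A)=e^{-nA/\gamma},\qquad A\ge0. \label{first}
\end{equation}
\emph{They determine all the $\Lambda_n'$. More precisely, the relations
(\ref{hg})--(\ref{areas}), with the properties listed there, have only one
solution $(h_n)$ such that each $u_n$ is a centred stationary function of the
areas and $\Lambda_1'$ is square integrable.}

\medskip
This characterizes, at finite $t$, the joint law of all the thermal cumulants
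for all numbers of lines. For long polymers the equations can be solved.
Define
\begin{equation}
\Phi_{NN'}(x,y)=\sum_{j=1}^{\min(N,N')}j\binom Nj\binom{N'}j
\frac{\sinh^{2j-2}x\;\sinh^{N+N'-2j}y}{\sinh^{N+N'}(x+y)} .
\end{equation}

\paragraph{Second result.}
\emph{As $t\to\infty$, the variables
$(\Lambda_N(z)-\langle\Lambda_N(z)\rangle)/\sqrt t$, for $N\ge1$ and
$|\Im z|<\pi$, become jointly Gaussian, and
$\langle\Lambda_N(z)\Lambda_{N'}(z')\rangle_c/t\to C_{NN'}(z-z')$, where}
\begin{equation}
C_{NN'}(z)=\gamma NN'+\frac{\gamma^2}{\pi^2}\int_0^\infty\!\!\int_0^\infty
dx\,dy\;y\cos\frac{zx}\pi\;e^{-\gamma xy/\pi^2}\,\Phi_{NN'}(x,y).
\label{second}
\end{equation}
\emph{These limits may be differentiated in $z$ and $z'$. For $N$ lines with
free or closed ends, $\overline W/\sqrt t$ becomes a centred Gaussian variable
with variance}
\begin{equation}
D_N=\lim_{t\to\infty}\frac{\big\langle\overline W^2\big\rangle}t
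=\frac{\gamma^2}{\pi^4}\int_0^\infty\!\!\int_0^\infty
dx\,dy\;x^2y\;e^{-\gamma xy/\pi^2}\,\Phi_{NN}(x,y). \label{winding}
\end{equation}

At large $\gamma$, dominated convergence lets us replace each $\sinh$ by its
argument. With $B$ the Euler Beta function,
\begin{equation}
D_N\sim\frac{\sqrt\gamma}{4\sqrt\pi}\sum_{j=1}^Nj\binom Nj^2
B\big(2j-\tfrac12,\,2N-2j+\tfrac12\big).
\end{equation}

For one line, $\Phi_{11}=1/\sinh^2(x+y)$. Its symmetry under
$x\leftrightarrow y$ gives at once
$D_1=-1+(2/\gamma-\partial_\gamma)C_{11}(0)$, which is the relation found
in~\cite{Brunet}. To recover the formula of~\cite{BD}, put $x=sp$ and
$y=s(1-p)$, and use
\[
\beta\int_0^1\!e^{-2\beta^2p(1-p)}dp=\int_0^\infty\!\! e^{-\lambda^2/2}\sin\beta\lambda\,d\lambda,
\quad
\int_0^\infty\frac{s\sin(2vs/\pi)}{\sinh^2s}ds=\frac\pi2(v\coth v)'.
\]
An integration by parts then gives
\[
C_{11}(0)=\frac{\gamma^{3/2}}{2\sqrt2}\int_0^\infty\lambda^2e^{-\lambda^2/2}
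\coth\frac{\lambda\sqrt\gamma}{2\sqrt2}\,d\lambda .
\]

For two lines, at small and at large $\gamma$ respectively,
\begin{align*}
C_{22}(0)&=4\gamma+\frac{\gamma^2}6-\Big(\frac1{180}-\frac1{4\pi^4}\Big)\gamma^3+O(\gamma^4),
&C_{22}(0)&\sim\frac{11\sqrt\pi}{16}\gamma^{3/2},\\
D_2&=\Big(\frac1{180}-\frac1{12\pi^2}+\frac1{2\pi^4}\Big)\gamma^2+O(\gamma^3),
&D_2&\sim\frac{7\sqrt{\pi\gamma}}{32}.
\end{align*}
The four coefficients of $C_{22}(0)$ agree with the replica prediction
of~\cite{DLD}, whose parameter is $c=\gamma/2$. The one-line relation does not
extend to two lines: it would give $11$ in place of $7$ in $D_2$.

\section{Derivation of (\ref{first}) and (\ref{second})}

\subsection{Equivalence to a classical integrable system}

The guiding idea is that the areas are action variables, and that
$\frac12\int\eta^2$ generates translations, under which the angle conjugate to
$A_{n,m}$ turns $n$ times. The Gaussian weight should then be
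$\exp(-\sum nA_{n,m}/\gamma)$. To turn this into a proof we work on a lattice.

Take a torus of width $L$ and length $M=2LJ+1$, with $J=\lfloor2Lt\rfloor\ge1$.
Note that $L$ and $M$ are coprime. Each site carries an independent Gamma
variable $\rho$ of mean $1$ and shape $\nu=L/\gamma$. With the shifts
$Sf(i,j)=f(i,j+1)$ and $Tf(i,j)=f(i-1,j)$, partition functions obey
\begin{equation}
S\chi=\rho\chi+T\chi. \label{lattice}
\end{equation}
A \emph{Bloch function} is a solution with $T^L\chi=w\chi$ and $S^M\chi=\mu\chi$,
where $w=e^z$. Then $\mu$ is an eigenvalue of an $L\times L$ transfer matrix
$\G^L_z$, to which the definitions of Section~1 apply. Appendix~A shows that,
jointly in law,
\begin{equation}
A^L_{n,m+nJ}\to A_{n,m}\qquad(L\to\infty). \label{conv}
\end{equation}

Write $q=\log\rho$ and $H=\sum\rho$. Call \emph{leaf} an affine space on which
the sums of $q$ along all rows and columns are fixed. On a leaf, the
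conditional law of $q$ is proportional to $e^{-\nu H}dq$. Appendix~B shows that
$H$ is there locally a function of the areas. It also constructs, for each
area $A_\alpha$, a divergence-free vector field that increases $A_\alpha$ at
unit rate and fixes the other areas. Integration by parts gives
\begin{equation}
\Big\langle\frac{\partial F}{\partial A_\alpha}\Big\rangle
=\Big\langle F\,\nu\frac{\partial H}{\partial A_\alpha}\Big\rangle
\quad\text{for}\quad F=(1-e^{-sA_\alpha})F_0,\quad
F_0=\prod_{\beta\ne\alpha}e^{-s_\beta A_\beta}, \label{ibp}
\end{equation}
where $s,s_\beta\ge0$. Finally, for $\alpha=(n,m+nJ)$ with $n,m$ fixed,
Appendix~B proves that
\begin{equation}
\Big\langle\Big|\nu\frac{\partial H}{\partial A_\alpha}-\frac n\gamma\Big|\Big\rangle\to0 .
\label{freq}
\end{equation}

Keep finitely many $s_\beta$ non-zero and let $L\to\infty$. By
(\ref{conv})--(\ref{freq}),
\[
\big\langle e^{-sA_{n,m}}F_0\big\rangle=\frac n{n+\gamma s}\,\langle F_0\rangle .
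\]
This proves the independence and the law (\ref{first}). The uniqueness
statement is proved in Appendix~C.

\subsection{Determination of $\Lambda_N$}

Let $R_n(a)$ be the continuous function with $R_n(0)=0$ that is linear on each
interval $[\frac{m-1}{nt},\frac m{nt}]$, with increment $nA_{n,m}/\gamma-1$. By
(\ref{first}), the $R_n$ are independent random walks with centred steps of
variance~$1$. Let $\Gamma_n$ be the primitive of $g_n$ that vanishes at the
right end of $\{h_n=0\}$. It sums the areas up to the label $h_n(a)$, the last
one possibly in part. Thus $n\Gamma_n(a)/\gamma=nta^*+R_n(a^*)$ for some $a^*$
with $h_n(a)-1\le nta^*\le h_n(a)$. In other words,
\begin{equation}
\frac n\gamma\Gamma_n=nta+u_n+R_n+e_n,\qquad
|e_n(a)|\le1+|R_n(a^*)-R_n(a)|, \label{stair}
\end{equation}
where $a^*$ is at most $|u_n(a)|+1$ steps away from $a$.

We move the origin of $a$ by an independent uniform amount in $[0,1/t]$. Then
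$u_n$, $e_n$ and $R_n'$ are jointly stationary under all shifts. Functions of
$k$ will denote Fourier multipliers, with $\partial_a=ik$.
Equation~(\ref{poisson}) reads
\begin{equation}
\Lambda_n'(z)-ntz=\frac{\pi k\,e^{-kb}}{\sinh\pi k}\,u_n. \label{mult}
\end{equation}
Computing $g_n'$ once from (\ref{hg}) and (\ref{mult}), and once from
(\ref{stair}), we obtain
\begin{equation}
u_{n+1}+u_{n-1}-2\cosh(\pi k)\,u_n=\frac{\gamma k\sinh\pi k}{\pi n}\,(u_n+R_n+e_n),
\qquad u_0=0, \label{rec}
\end{equation}
on every bounded band of frequencies.

Let $G_{nm}(k)$, for $n,m\ge1$, be the inverse of the tridiagonal matrix with
diagonal entries $2\cosh\pi k+\gamma k\sinh(\pi k)/(\pi n)$ and off-diagonal
entries $-1$. Let $G^0$ be its value at $\gamma=0$. By the maximum principle,
\begin{equation}
0\le G_{nm}\le G^0_{nm}=\frac{e^{-\pi|k||n-m|}-e^{-\pi|k|(n+m)}}{2\sinh\pi|k|}
\le\min(n,m)\,e^{-\pi|k|(|n-m|+1)}. \label{G0}
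\end{equation}
Appendix~C proves that
\begin{equation}
u_n=-\sum_mK_{nm}(R_m+e_m),\qquad K_{nm}=\frac{\gamma k\sinh\pi k}{\pi m}G_{nm},
\label{rep}
\end{equation}
and that $\|e_m\|\le Ct^{1/4}m^{1/8}$ for $t\ge1$. We insert (\ref{rep}) into
(\ref{mult}) and integrate in $a$:
\begin{equation}
\Lambda_N(z)-\frac{Ntz^2}2=\text{const}+N\eta_0
+\gamma\sum_m\frac{e^{-kb}G_{Nm}}m\,(R_m'+e_m'). \label{linear}
\end{equation}
Once $N\eta_0$ is taken out, the constant of integration is a shift-invariant
function of the ergodic modes. It is therefore deterministic.

For fixed $N$ and $|b|\le b_0<\pi$, (\ref{G0}) gives
$\sup_k|k|e^{-kb}G_{Nm}/m\le C/m^2$. The terms $e_m'$ thus contribute
$O(t^{1/4})$ in norm. Their sum is analytic in $z$. By the mean value property,
the same bound holds at each fixed $z$, without the random shift, and for all
derivatives.

The terms $R_m'$ form a sum of the independent steps of the walks, with
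coefficients that are bounded uniformly in $t$. Lindeberg's theorem gives the
Gaussian limit. The function $R_m'$ has the covariance of a white noise of
strength $mt$ averaged over intervals of length $1/(mt)$. The variable $\eta_0$
is independent of the areas and has variance $\gamma t$. Hence
\begin{equation}
C_{NN'}(z)=\gamma NN'+\gamma^2\int\frac{dk}{2\pi}\,e^{ikz}\sum_m\frac{G_{Nm}G_{N'm}}m .
\label{covG}
\end{equation}

\subsection{Determination of $G_{nm}$}

Put $x=\pi k>0$ and $c=\gamma x/\pi^2$, so that the diagonal entries are
$2\cosh x+(c/n)\sinh x$. The M\"obius map
\[
f(s,y)=\frac{\sinh y+s\sinh(x-y)}{\sinh(x+y)-s\sinh y}
=\frac1{\sinh(x+y)}\Big[\sinh y+\frac{s\sinh^2x}{\sinh(x+y)-s\sinh y}\Big]
\]
satisfies $f(s,0)=s$ and $\sinh x\,\partial_yf=(1-2s\cosh x+s^2)\,\partial_sf$.
The power $f^m$ satisfies the same equation. Let $b_n(y)$ be $n$ times the
coefficient of $s^n$ in $f^m$. Then
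\[
\frac{\sinh x}n\,\partial_yb_n=b_{n+1}+b_{n-1}-2\cosh(x)\,b_n,\qquad b_n(0)=m\,\delta_{nm}.
\]
The binomial formula gives $b_n=\sinh^2(x)\,\Phi_{nm}(x,y)$. Moreover
$0\le b_n\le n$, because $f(1,y)\le1$; this excludes the exponentially growing
solution of the recurrence. A Laplace transform in $y$ then gives
\begin{equation}
G_{nm}=\sinh x\int_0^\infty dy\;e^{-cy}\,\Phi_{nm}(x,y).
\end{equation}
This holds for all $c>0$ at fixed $x$. Differentiating the inverse matrix gives
$\partial_cG_{NN'}=-\sinh x\sum_mG_{Nm}G_{N'm}/m$. The sum in (\ref{covG}) is
therefore $\int_0^\infty y\,e^{-cy}\Phi_{NN'}\,dy$, which proves (\ref{second}).
Formula (\ref{winding}) follows from (\ref{ends}) and $D_N=-C_{NN}''(0)$.

\section*{Conclusion}

In the coordinates $A_{n,m}$, the disorder seen by the spectrum is a product
measure at every length. This gives the Gaussian fluctuations of the winding
number and of the free energy for any number of non-crossing lines.

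Two limitations should be noted. At finite $t$, the law of the thermal
cumulants is characterized by equations and is not given in closed form; the
higher disorder cumulants would require the remainder $e_n$. Also,
independence from the end conditions has been proved only for $\overline W$.
The statements on the free energy and the higher thermal cumulants concern
$\Lambda_N$.

\appendix
\numberwithin{equation}{section}

\section{The lattice spectrum and its continuum limit}

\subsection{The spectral curve}

Equation (\ref{lattice}) is the Kasteleyn equation of a dimer model on the
hexagonal lattice. As $L$ and $M$ are coprime, the edges of types $S$ and $T$
form a single cycle. Every positive weighting therefore takes this form after
a gauge change and a rescaling of $w$. The curve
$\Pi(w,\mu)=\det(\mu-\G^L_z)=0$ has the Newton triangle $(0,0),(M,0),(0,L)$,
with $\mathsf g=(L-1)(M-1)/2$ interior points. It has one point at infinity,
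where $\zeta=w^{1/L}$ has a simple pole and $\mu\sim\zeta^M$. We use two known
facts, from \cite[Theorem~5.1]{KOS} and \cite[Section~2.2 and Theorem~1]{KO};
see also \cite{vMM}, and \cite{GoK,BCT} for general fundamental domains.
\begin{itemize}
\item[(H1)] The curve is a Harnack curve. Two of its points with the same
non-zero $|w|$ and $|\mu|$ are equal or complex conjugate. Its only possible
singularities are real ovals shrunk to points. For almost every $\rho$ it is
smooth, with genus $\mathsf g$ and with $\mathsf g$ compact ovals.
\item[(H2)] In the smooth case, $\chi(0,0)$ vanishes at exactly one point
$P_\beta$ of each oval. For $0\le l<L$, the ratio $\chi(-l,0)/\chi(0,0)$ is
$O(\zeta^l)$ at infinity. Elsewhere it has at most simple poles, at the
$P_\beta$.
\end{itemize}

For $(-1)^{n-1}w>0$, the $n\times n$ minors of $\G^L_z$ count non-intersecting
paths. They are positive because $M>2L$. By the Perron--Frobenius theorem,
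$\mu_1\cdots\mu_n$ is then positive and $|\mu_n|>|\mu_{n+1}|$; moreover
$|\mu_1\cdots\mu_n|$ is maximal there for given $|w|$. For non-real $w$, the
eigenvalues are non-zero, and by (H1) their order by modulus makes each one
analytic. So $\Lambda_n$ is analytic for $|b|<\pi$.

For $(-1)^nw>0$, apply the same remark to $n-1$ and $n+1$. The pair
$\mu_n,\mu_{n+1}$ is separated from the other eigenvalues and has a positive
product. Either it is a non-real conjugate pair, and $g_n=0$, or it is real,
and $h_n$ is an integer.

By (H1), $|\mu_n(a+ib)|$ is monotone for $\pi(n-1)<b<\pi n$. It decreases,
because $|\mu_1\cdots\mu_n|$ is maximal at the lower end and
$|\mu_1\cdots\mu_{n-1}|$ at the upper end. By the Cauchy--Riemann equations,
$\arg\mu_n$ is non-decreasing in $a$, and so is $h_n$. Since $e^{\Lambda_n}$ is
algebraic in $w$, $\Im\Lambda_n$ is bounded, and (\ref{poisson}) holds. Hence
$h_n$ goes from $\Lambda_n'(-\infty)=0$ to $\Lambda_n'(+\infty)=nM/L$.

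There are exactly $\mathsf g$ pairs $(n,m)$ with $0<n<L$ and $0<m<nM/L$. Over
each interval $\{h_n=m\}$ the two real eigenvalues form one oval. Its area in
the plane $(a,\log|\mu|)$ is $A_{n,m}$.

\subsection{Convergence of the transfer matrix}

Set $\hat\G_z(i/L,i'/L)=L\,2^{-M}e^{-Jz}(\G_z^L)_{ii'}$. One step of
(\ref{lattice}), divided by $2$, is a random walk step plus a multiplicative
noise $(\rho-1)/2$. This noise is centred, has variance $\gamma/(4L)$, and is
$O(L^{-1/2})$ in every $L^p$ norm. The drift of the walk amounts to $J$ full
turns and half a site.

With space step $1/L$ and time step $1/(4L^2)$, this is the intermediate
disorder limit~\cite{AKQ,CSZ}: the expansion of $\hat\G_z$ in powers of the
noise converges to the Wiener chaos expansion of $\G_z$. That argument needs
only the local limit theorem and the Gaussian bounds for the walk, which hold
on the ring for bounded $z$. The same bounds and Burkholder's inequality give,
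for every $p$ and bounded $z$,
\begin{equation}
\|\hat\G_z(x,x')\|_p\le C_p,\qquad
\|\hat\G_z(x+d,x')-\hat\G_z(x,x')\|_p\le C_p|d|^{1/2}, \label{mom}
\end{equation}
and likewise in $x'$. So $\hat\G_z\to\G_z$ in law, uniformly in $x,x'$ and
locally uniformly in $z$. By Skorokhod's theorem we may assume that the
convergence is almost sure.

We also need, for bounded real $a$,
\begin{equation}
\|1/\hat\G_a(x,x')\|_p\le C_p. \label{neg}
\end{equation}
This follows from Talagrand's convexity argument. Write $X=\hat\G_a(x,x')$. A
pair of paths sharing $O$ weights contributes a factor $(1+1/\nu)^O$ to
$\langle X^2\rangle$ and $O(1+1/\nu)^O$ to $\langle|\nabla_qX|^2\rangle$. By
(\ref{mom}) with a larger $\gamma$, the latter average is at most $C\nu$. The
Paley--Zygmund inequality then gives a set $\mathcal A$, of probability at
least $c>0$, on which $X\ge c$ and $|\nabla_q\log X|^2\le C\nu$. As $\log X$ is
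convex in $q$,
\[
\log X\ge\log c-\sqrt{C\nu}\,\operatorname{dist}(q,\mathcal A).
\]
Given $\min q\ge-B$, the law of $q$ is log-concave with curvature at least
$\nu e^{-B}$. So $\sqrt\nu\operatorname{dist}(q,\mathcal A)$ has Gaussian
tails~\cite{Ledoux}. The event $\min q<-B$ has probability at most
$LMe^{-\nu(B-1)}$. Jensen's inequality over paths gives
$\langle X^{-2p}\rangle\le Ce^{C_pM/\nu}=e^{O(L)}$. For large $B$ this event is
thus negligible by the Cauchy--Schwarz inequality, and (\ref{neg}) follows.

\subsection{Convergence of the spectrum}

The rescaled eigenvalues converge locally uniformly in $z$. We first show that
none of the limits is zero. The operator $\G_z$ is of trace class, as a product
of two Hilbert--Schmidt operators. The $n$-th elementary symmetric function of
its eigenvalues at $z=a+i\pi(n-1)$ is the partition function of $n$ closed
lines. Its mean is positive, being that of the system without disorder. The
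event that it is positive depends neither on $a$ nor on the $x$-independent
modes, and it is invariant under $\eta\to\tilde\eta$. It therefore has
probability one. As $n$ is arbitrary, no eigenvalue vanishes for real $w$. By
monotonicity in $b$, none vanishes anywhere.

For $\pi(n-1)<b<\pi n$, the limit $\log|\mu_n|$ is harmonic and non-increasing
in $b$. If it were not strictly decreasing, it would be independent of $b$,
and so linear in $a$. This contradicts the stationarity of
$\log|\mu_n|-ta^2/2$. Thus $|\mu_n|>|\mu_{n+1}|$ unless $(-1)^nw>0$, as on the
lattice.

Near a point with $(-1)^nw>0$, either the pair consists of two distinct
analytic branches, or both members are close to one non-zero value. In both
cases $\mu_n$ converges uniformly up to that point. So
$\Lambda_n^L-nM\log2-nJz\to\Lambda_n$ locally uniformly on $|b|\le\pi$. In
particular $h_n^L-nJ\to h_n$ and $g_n^L\to g_n$.

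Since $h_n$ is monotone and $u_n$ is stationary, the ergodic theorem gives
$h_n(a)\sim nta$ at infinity. Each area equals $\int g_n\,\phi(h_n-m)\,da$,
where $\phi$ is continuous, supported in $[-\frac12,\frac12]$, and $\phi(0)=1$.
This proves (\ref{conv}). By recurrence, $\Im\Lambda_n-ntab$ is bounded on a
sequence of vertical segments going to $\pm\infty$. The maximum principle then
gives (\ref{poisson}).

\subsection{End conditions}

Label the lines on the unrolled lattice so that $x_{p+N}=x_p+L$, and let
$\sigma$ be the relabelling $x_p\to x_{p+1}$. Let $Z(X,Y)$ be the partition
function between two configurations. Replacing two families of lines by their
pointwise minimum and maximum preserves the product of their weights. The four
functions theorem~\cite{AD} then gives
\[
Z(X,Y)\,Z(X',Y')\ge Z(X,Y')\,Z(X',Y)\qquad\text{for }X\le X',\ Y\le Y'.
\]
Given the ends on the cylinder, the law of $W$ is proportional to
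$Z(X,\sigma^WY)=Z(\sigma^{-W}X,Y)$. The inequality shows that this law is
stochastically increasing in $X$ and decreasing in $Y$.

Two configurations in the fundamental domain satisfy
$\sigma^{-N}Y\le Y'\le\sigma^NY$. The conditional means of $W$ for different
ends therefore differ by at most $2N$. Both $\overline W$ and $\Lambda_N'(0)$
are averages of such means; for $\Lambda_N'(0)$ the ends are weighted by the
Perron vectors. This proves (\ref{ends}) on the lattice. It passes to the limit
because the closed partition function, and hence the free one, stays positive.

\section{Angle variables and frequencies}

\subsection{Proof of (\ref{ibp})}

On a leaf, $\Pi(0,\mu)$ and $\Pi(w,0)$ are fixed, so only the $\mathsf g$
interior coefficients of $\Pi$ vary. Hence
$\delta(\log\mu)\,dz=-\delta\Pi\,dz/(\mu\,\partial_\mu\Pi)$ is a holomorphic
differential, and its period around the oval $\beta$ is $\delta A_\beta$. As
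in~\cite{KO}, the areas are therefore local coordinates for smooth curves, and
\begin{equation}
\omega_\alpha=\frac{\partial\log\mu}{\partial A_\alpha}\,dz
\quad\text{satisfies}\quad\oint_\beta\omega_\alpha=\delta_{\alpha\beta}.
\label{omega}
\end{equation}
Define the angles $\theta_\alpha=-\sum_\beta\int^{P_\beta}\omega_\alpha$ modulo
$1$, integrating along each oval from its right end.

On periodic functions, set
\[
\Po=\frac{(1-S^{-1})(1-T^{-1})}{S^{-1}-T^{-1}}=\frac{(S-1)(1-T)}{S-T},
\]
with $\Po=0$ on constants. The denominators vanish on no other Fourier mode,
because $L$ and $M$ are coprime. The matrix $\Po$ is antisymmetric, and its
range is tangent to the leaves.

Fix a real $a$, and let $Q$ be the point $(e^a,\mu_1(a))$ of the curve. Let
$\psi$ be the positive Bloch function at $Q$. Let $\varphi$ solve the adjoint
equation $S^{-1}\varphi=\rho\varphi+T^{-1}\varphi$ with the inverse
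multipliers, normalized by $\sum_i\varphi\,S\psi=1$ on each row. First-order
perturbation theory gives $\nabla_q\Lambda_1(a)=\varphi\rho\psi$. The two
equations imply
$(1-S^{-1})(\varphi\rho\psi)=(S^{-1}-T^{-1})(\varphi\,T\psi)$. The flow
generated by $\Lambda_1(a)$ is thus
\[
\dot q=\Po\nabla\Lambda_1(a)=\varphi\,T\psi-\psi\,T^{-1}\varphi .
\]

For a Bloch function $\chi$ at another point $P$, the equations
\[
(S-1)E=\chi\,T^{-1}\varphi,\qquad(T-1)E=\chi\,S^{-1}\varphi
\]
are compatible and have a quasi-periodic solution $E$. One has
\[
(S-T-\rho)(\psi E)=\chi\,\big[S\psi\,T^{-1}\varphi-T\psi\,S^{-1}\varphi\big]=-\rho\,\dot q\,\chi .
\]
So $\dot\chi=-\psi E$ keeps $\chi$ a Bloch function with the same multipliers,
and the flow preserves the curve. At the origin,
\[
-\frac{\dot\chi(0,0)}{\chi(0,0)}=\frac{\psi(0,0)}{e^{z-a}-1}
\sum_{l=0}^{L-1}\varphi(-l,-1)\,\frac{\chi(-l,0)}{\chi(0,0)} .
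\]
By (H2), this function of $P$ is regular at infinity. At the points with
$w=e^a$ other than $Q$ the sum vanishes, since left and right eigenvectors are
orthogonal. Near $Q$ the function behaves as $1/(z-a)$. At $P_\beta$ its residue
is the velocity $\dot P_\beta$. We multiply by $\omega_\alpha$ and sum the
residues:
\[
\dot\theta_\alpha=\frac{\omega_\alpha}{dz}(Q)=\frac{\partial\Lambda_1(a)}{\partial A_\alpha}.
\]

The functions $\partial\Lambda_1(a)/\partial A_\beta$ of $a$ are linearly
independent. Hence each field $\Po\nabla A_\beta$ preserves the curve, and
\begin{equation}
(\Po\nabla A_\beta)\cdot\nabla\theta_\alpha=\delta_{\alpha\beta}. \label{canon}
\end{equation}
The field $V_\alpha=-\Po\nabla\theta_\alpha$ is therefore tangent to the leaf and
divergence-free, with $V_\alpha\cdot\nabla A_\beta=\delta_{\alpha\beta}$.

At infinity, $\log\mu=M\log\zeta+H/(L\zeta)+O(\zeta^{-2})$. So $H$ is a function
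of the curve, and $\omega_\alpha=-H_\alpha\,d(1/\zeta)$ there, with
$H_\alpha=\partial H/\partial A_\alpha$. By (\ref{omega}), $\omega_\alpha$
vanishes at least twice on each of the other ovals. This accounts for all its
$2\mathsf g-2$ zeros, so $H_\alpha\ne0$. Along a forward trajectory of
$V_\alpha$ no oval collapses and $A_\alpha$ grows at unit rate, so the
trajectory cannot stay in a compact set. As $H$ is proper on the leaf, it
follows that $H_\alpha>0$.

We now integrate by parts along $V_\alpha$, with cutoffs at small areas and at
large $H$. The cutoffs on $A_\beta$, $\beta\ne\alpha$, are constant along
$V_\alpha$. The cutoff on $A_\alpha$ gives a vanishing term, since $F=0$ at
$A_\alpha=0$. Positivity of $FH_\alpha$ and Fatou's lemma show that $FH_\alpha$
is integrable, so the cutoff on $H$ gives a vanishing term too. This
proves~(\ref{ibp}).

\subsection{Proof of (\ref{freq})}

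Consider the flow $\dot q=\Po\nabla H=\Po\rho$, with time $\tau$. It preserves
the curve and the law of $q$. By (\ref{canon}), $\dot\theta_\alpha=H_\alpha$.
Substitution in (\ref{lattice}) shows that all Bloch functions evolve by
\[
\dot\chi=T\chi+d\,\chi,\qquad\text{where }(S-T)d=(1-T)\rho .
\]
Let $a$ be the midpoint of the gap $\alpha=(n,m+nJ)$, and put $\zeta=e^{a/L}$.
Let $\chi$ be the real Bloch function at the point $P=((-1)^ne^a,\mu_n)$, and
$\psi$ the positive one at $w=1$. On the row $j=0$, set
$f_i=\zeta^i\chi_i/\psi_i$ and $r_i=\psi_{i-1}/\psi_i$. Then
\begin{equation}
\dot f_i=r_i(\zeta f_{i-1}-f_i),\qquad f_{i+L}=(-1)^nf_i. \label{transport}
\end{equation}

At every point of the oval, $\chi$ changes sign exactly $n$ times per period,
whatever signs are given to its zeros. Indeed, $\chi$ lies in the leading
invariant space of dimension $n+1$, and is orthogonal to the leading left
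invariant space of dimension $n-1$. Both spaces have positive Pl\"ucker
coordinates. By~\cite{GaK}, $\chi$ then has $n-1$ or $n$ sign changes on $L$
consecutive sites, and the sign of $w$ fixes the parity over a period.

A zero of $f$ thus lies between opposite signs, and by (\ref{transport}) the
sign changes move only to the right. Let $X(\tau)$ be the position of one of
them. A sign change passes through the site $0$ exactly when $P_\alpha$ passes
through $P$. The point $P_\alpha$ never stops, since
$\dot\chi_0=\chi_{-1}\ne0$ at a zero. Its number of turns differs from
$|\theta_\alpha(\tau)-\theta_\alpha(0)|$ by a bounded amount. So the mean speed
$v=\lim X/\tau$ satisfies $H_\alpha=nv/L$, that is,
\begin{equation}
\nu H_\alpha=\frac n\gamma\,v . \label{speed}
\end{equation}

It remains to show that $v\to1$. Let $\tilde f$ equal $|f|$ between two
consecutive sign changes, and $0$ elsewhere. Then
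$\partial_\tau\tilde f_i\le r_i(\zeta\tilde f_{i-1}-\tilde f_i)$. For real
$\kappa$, the logarithmic derivative of $\max_ie^{\kappa i}\tilde f_i$ is
therefore at most $\max_ir_i(\zeta e^\kappa-1)$. Taking the $n$ pieces of one
period, we get
\[
\log\max|f|+\kappa X(\tau)\le\text{const}+\int_0^\tau\max_i\,r_i(\zeta e^\kappa-1)\,d\tau'.
\]
Put $\delta=\max|f_{i-1}-f_i|/\max|f|\le2$. By (\ref{transport}), the derivative
of $\log\max|f|$ is at least $-(|\zeta-1|+\zeta\delta)\max r_i$. We divide by
$\tau$, average given the curve, and let $\tau\to\infty$. For $|\kappa|\le1$ this
gives $\kappa v\le e^\kappa-1+C\epsilon$, where
\[
\epsilon=\Big\langle\max|r_i-1|+(|\zeta-1|+\zeta\delta)\max r_i\ \Big|\ \text{curve}\Big\rangle .
\]
Using both signs of $\kappa$, we find $|v-1|\le\kappa+C\epsilon/\kappa$ for
$0<\kappa\le1$.

We check that $\langle\epsilon\rangle\to0$. Since $\psi$ is a positive
eigenvector,
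\[
|r_i-1|\le\max_{x,x'}\frac{|\hat\G_0(x-1/L,x')-\hat\G_0(x,x')|}{\hat\G_0(x,x')} .
\]
By (\ref{mom}), (\ref{neg}) and a union bound, this tends to $0$ in every
$L^p$. In the same way, $\max\psi/\min\psi=O(L^{1/8})$ in probability. By
Appendix~A, the position $a$ and the inverse of the rescaled eigenvalue $\mu_n$
are tight. The eigenvalue equation and (\ref{mom}), made locally uniform in $z$
by Cauchy's formula, give $\max|\chi_{i-1}-\chi_i|=O(L^{-1/4})\max|\chi|$ over
one period. Hence $\zeta\to1$ and $\delta\to0$ in probability.

For uniform integrability we bound $\zeta$. Let $\rho_*=\max\rho$; its moments
are bounded in $L$. For every real $a'$,
\[
nMa'/L\le\Lambda_n(a')\le nM\log(e^{a'/L}+\rho_*).
\]
Take $e^{a'/L}=11\rho_*$. Convexity on $[a'-L,a']$ gives
$\Lambda_n'(a')\ge\frac34nM/L$. By (\ref{poisson}), $h_n(a'+3)\ge0.7\,nM/L$,
which exceeds $m+nJ$ for large $L$. So $\zeta\le12\rho_*$. Therefore
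$\langle\epsilon\rangle\to0$, and (\ref{speed}) gives (\ref{freq}).

\section{Bounds on the remainder, and uniqueness}

\subsection{A first bound}

Let $B_s$ be a walk with the steps of $R_n$. For $0<\epsilon\le1$, the
exponential martingale inequality shows that $\sup_s(|B_s|-\epsilon|s|)$ has
norm at most $C/\epsilon$. Optimizing over $\epsilon$ in (\ref{stair}) gives
\begin{equation}
\|e_n\|\le C(1+\|u_n\|)^{1/2}. \label{e}
\end{equation}

We now show that $\|u_n\|\le C_tn^2$, where $C_t$ may depend on $t$. By Jensen's
inequality, $\Lambda_1(a)$ lies between $\iint\log\G_a$ and
$\frac12\log\iint\G_a^2$. It is square integrable by (\ref{mom}) and
(\ref{neg}), and so is $\Lambda_1'$ by convexity. Solving (\ref{rec}) forward
gives, on the band $|k|\le1/n$,
\[
u_n=\frac{\sinh n\pi k}{\pi k}(\Lambda_1'-ta)
+\sum_{m<n}\frac{\gamma k\sinh(n-m)\pi k}{\pi m}\,(u_m+R_m+e_m).
\]

Let $\phi^\pm$ be two rapidly decreasing probability densities with Fourier
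transforms supported in $[-1,1]$. Choose them with mass $9/10$ on the positive
and on the negative half-line respectively, and set
$\phi_n^\pm(a)=\phi^\pm(a/n)/n$. The spectral density of $R_m$ is at most
$mt/k^2$, so
\[
\|\phi_n^\pm*u_n\|\le C_t\Big(n+\frac1n\sum_{m<n}\frac{\|u_m\|}m\Big).
\]
Since $u_n(a)+nta$ is non-decreasing,
\[
\tfrac9{10}|u_n|\le|\phi_n^+*u_n|+|\phi_n^-*u_n|+C_tn^2+\phi_n^0*|u_n| ,
\]
where $\phi_n^0\ge0$ collects the two remaining tails and has mass $2/10$. We can
iterate this inequality because $u_n$ grows at most linearly in $a$. This gives
$\|u_n\|\le C_t(n^2+n^{-1}\sum_{m<n}\|u_m\|/m)$, and the claim follows by
induction on $n$.

\subsection{Proof of (\ref{rep})}

On a band $k_0\le|k|\le1/k_0$, the non-zero homogeneous solutions of (\ref{rec})
grow exponentially in $n$. The first bound excludes them, so (\ref{rep}) holds
on that band. The process $u_n$ is ergodic, and it is centred by the symmetry
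$x\to-x$. It thus has no component at $k=0$. The following bounds allow us to
let $k_0\to0$.

The maximum principle gives $\sum_mK_{nm}\le1$. Together with (\ref{G0}), this
yields
\[
\sup_kK_{nm}\le\frac{C\min(n,m)}{m\,(1+|n-m|)^2},\qquad
mK_{nm}\le C\min(nk^2,|k|,n).
\]
Consequently,
\[
\Big\|\sum_mK_{nm}R_m\Big\|^2\le t\int\frac{dk}{2\pi k^2}\sum_mmK_{nm}^2\le Ct\log2n .
\]
Suppose that $\|u_m\|\le Um^{2s}$ for all $m$, with $0\le s\le1$. By (\ref{e}),
the series (\ref{rep}) converges and
\[
\|u_n\|\le C\sqrt{t\log2n}+C(1+U)^{1/2}n^s ,
\]
with $C$ independent of $t$. Starting from $s=1$, three steps show that
$U=\sup_n\|u_n\|n^{-1/4}$ is finite. A fourth step gives
$U\le C\sqrt t+C(1+U)^{1/2}$. For $t\ge1$ we conclude that $U\le C\sqrt t$, and
so $\|e_m\|\le Ct^{1/4}m^{1/8}$.

\subsection{Uniqueness}

These bounds use only the relations of Section~1, the law of the areas, the
fact that each $u_n$ is stationary, ergodic and centred, and the square
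integrability of $\Lambda_1'$. Take two jointly stationary solutions with these
properties and the same areas, and write $\Delta$ for their difference. Both
points $(h_n,\Gamma_n)$ lie on one monotone staircase, so
$\Delta u_n\,\Delta\Gamma_n\ge0$. By (\ref{stair}),
$\|\Delta\Gamma_n\|\le C_tn^{-3/4}$, which is square summable. Subtracting the
two equations (\ref{rec}) and solving as above gives
\[
\Delta u=-\mathcal K\,\Delta\Gamma,\qquad\mathcal K=\frac{k\sinh\pi k}\pi\,G^0 .
\]

The matrix $\mathcal K(k)$ is positive. By (\ref{G0}), it differs from
$|k|/2\pi$ by a matrix that is bounded uniformly in $k$. We may therefore sum
over $n$:
\[
0\le\sum_n\langle\Delta u_n\,\Delta\Gamma_n\rangle
=-\langle\Delta\Gamma\cdot\mathcal K\,\Delta\Gamma\rangle\le0 .
\]
Hence $\mathcal K\Delta\Gamma=0$ and $\Delta u=0$.

Apply this first to two samples of the medium that are conditionally
independent given their areas. It shows that the $h_n$, and by (\ref{poisson})
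the $\Lambda_n'$, are functions of the areas. Applied to any other solution, it
gives the uniqueness stated in the first result.

\end{document}
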